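\documentclass[12pt, reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question}{Question}
\newtheorem*{introA}{Theorem \ref{thm:main}}
\newtheorem*{introB}{Theorem \ref{thm:metric}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}

\title{Almost sure periodicity of minimizing measures on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the measure-theoretic form of Ma\~n\'e's conjecture on every closed surface other than the torus, orientable or not.
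After a random potential is added to a Tonelli Lagrangian, the minimizing measure of a given cohomology class is almost surely unique and carried by a periodic orbit or an equilibrium.
On the torus, the only other possibility is an invariant Lipschitz torus.
We deduce that, away from the torus, the stable norm of almost every metric in a conformal class has a unit ball whose vertices account for almost every normal direction.
No curvature or hyperbolicity assumption is made.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

Given a Tonelli Lagrangian $L$ on a closed manifold $M$ and a class $c \in H^1(M;\RR)$, Mather \cite{Mather} singled out the invariant measures that minimize the average of $L - c$.
Ma\~n\'e conjectured that, after adding a generic potential to $L$, there is only one such measure and it is carried by a periodic orbit or an equilibrium \cite{Mane}.
The results closest to ours are the following.

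\begin{itemize}
\item The minimizing measure is generically unique \cite{Mane}, and the exceptional potentials are also negligible in a measure-theoretic sense \cite{Bernard10}.
\item On orientable surfaces, Massart proved a form of the conjecture in which $c$ is perturbed together with the potential \cite{Massart03}.
\item Figalli and Rifford closed minimizing orbits by $C^2$-small potentials, assuming the existence of sufficiently regular critical subsolutions \cite{FR}.
\item On surfaces, Contreras, Figalli and Rifford showed that Aubry sets are $C^2$-generically hyperbolic \cite{CFR}, and Contreras proved the conjecture in the $C^2$ topology \cite{Contreras}.
\end{itemize}

These periodicity results are topological, and do not say how likely periodicity is.
In ergodic optimization, Hunt and Ott conjectured that optimal orbits are periodic with probability one \cite{HO}.
This has been established for shifts, in spaces of very regular observables \cite{BZ, DLZ}, and for analytic expanding circle maps \cite{GSZ}.
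The corresponding problem for Lagrangians, where there is no expansion to rely on, is the following.

\begin{question}
Is the minimizing measure periodic for almost every potential? For a typical potential, is it periodic for Lebesgue almost every class?
\end{question}

KAM theory shows that the answer is negative on the torus.
We show that it is positive on all other closed surfaces, and that on the torus, invariant tori are the only obstruction.

Throughout, $M$ is a closed connected surface.
By a \emph{random function} we mean a series
\[
U = \sum_{j \geq 1} \xi_j V_j
\]
that converges almost surely in $C^2(M)$, where the $V_j$ are smooth functions spanning a dense subspace of $C^1(M)$, and the $\xi_j$ are independent real random variables with densities.
For example, one may take a basis of Laplace eigenfunctions with rapidly decaying Gaussian coefficients.

\begin{introA}
Let $L$ be a Tonelli Lagrangian on $M$, let $c \in H^1(M;\RR)$, and let $U$ be a random function.
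Almost surely, $L+U$ has exactly one $c$-minimizing measure, and its support is one of the following.
\begin{enumerate}[(i)]
\item An equilibrium.
\item A periodic orbit.
\item A Lipschitz graph over all of $M$, in which case $M$ is a torus.
\end{enumerate}
Moreover, for almost every $U$, this conclusion holds for Lebesgue almost every $c$.
\end{introA}

The law of $U$ can be chosen with compact support in $C^\infty(M)$, and $L$ is arbitrary.
The good potentials are therefore prevalent in the sense of \cite{HSY}, and in particular dense in the $C^\infty$ topology.

The content of the theorem is that supports with a Cantor set as cross section have probability zero.
We rule them out without constructing a perturbation that closes an orbit.
Mather's $\alpha$ function is convex in the potential, so along any line it is twice differentiable almost everywhere.
A finite second derivative forces the potential to have almost exactly its mean value on every closed pseudo-orbit with small jumps.
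We show that this is incompatible with the presence of gaps in the cross section.

The question also arises in the following two settings.

\subsection*{Devil's staircases}

As $c$ varies, the direction of the rotation vector locks onto rational values.
In the study of Frenkel--Kontorova chains, such a staircase is called \emph{complete} if the locked parameters have full measure \cite{Aubry}.
Theorem \ref{thm:main} says that, on a surface other than the torus, the staircase is complete for almost every potential.

\subsection*{Stable norms}

For a Riemannian metric, the minimal action is encoded by the stable norm on $H_1(M;\RR)$.
Its unit ball was studied by McShane and Rivin for hyperbolic punctured tori \cite{MR}, and near rational directions by Massart \cite{Massart97}.
Thurston proved a related genericity statement for maximally stretched curves between hyperbolic surfaces \cite[\S 10]{Thurston}.
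Call a point of the unit ball a \emph{vertex} if its normal cone has non-empty interior.

\begin{introB}
Let $g$ be a smooth metric on $M$, where $M$ is not a torus and $H^1(M;\RR) \neq 0$, and let $U$ be a random function.
Almost surely on the event $\min U > -1$, the metric $(1+U)g$ has the following properties.
\begin{enumerate}[(i)]
\item For Lebesgue almost every $c$, the $c$-minimizing measure is unique and carried by a simple closed geodesic.
\item The normal cones at the vertices of the stable unit ball cover $H^1(M;\RR)$ up to a null set, and the ball is the closed convex hull of its vertices.
\end{enumerate}
\end{introB}

We do not know whether this holds for every metric, and we make no claim about the hyperbolicity of the periodic orbits.

\subsection*{Earlier uses of the techniques}

Deducing uniqueness from the first derivative of the minimal action goes back to Ma\~n\'e \cite{Mane}; see also \cite{Bernard10}.
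Second differences with respect to $c$ were used by Evans and Gomes \cite{EG} to estimate solutions of the Hamilton--Jacobi equation.
The use of short paths in a graph of cells is in the spirit of Bressaud and Quas \cite{BQ}.
Summing along gaps to reduce a function to finitely many parameters, as we do in Lemma \ref{lem:coboundary}, is familiar from Bonahon's work on transverse H\"older distributions \cite{Bonahon}.

\subsection*{Organization of the paper}

Section \ref{sec:background} recalls what we need about minimizing measures and flows on surfaces.
In Section \ref{sec:response}, we turn a bound on second differences of $\alpha$ into two properties of the first return map.
Section \ref{sec:cantor} shows that no return map on a Cantor set has both properties, and makes no reference to Lagrangians.
Theorems \ref{thm:main} and \ref{thm:metric} are proved in Section \ref{sec:proofs}.

\section{Background}
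\label{sec:background}

\subsection{Minimizing measures and subsolutions}

A \emph{Tonelli Lagrangian} is a $C^2$ function $L \colon TM \to \RR$ that is superlinear, with positive definite Hessian, on each fibre.
Let $H$ be the dual Hamiltonian, and $\pi \colon TM \to M$ the projection.
Represent $c$ by a smooth closed $1$-form $\omega$ depending linearly on $c$, and regard $1$-forms as functions on $TM$.
Set
\[
\alpha(L,c) = - \min_\mu \int (L - \omega) \, d\mu,
\]
where $\mu$ ranges over the probability measures invariant under the Euler--Lagrange flow.
The minimum is attained \cite{Mather}, and the measures attaining it are called \emph{$c$-minimizing}.
We use one substantial result from weak KAM theory.

\begin{theorem}[\cite{CIPP, Bernard07}]
\label{thm:subsolution}
There is a $C^1$ function $u \colon M \to \RR$ with Lipschitz derivative such that $H(x, \omega_x + d_x u) \leq \alpha(L,c)$ for all $x \in M$.
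\end{theorem}

Fix such a $u$, and put
\[
\widehat L = L - \omega - du + \alpha(L,c), \qquad X(x) = \partial_p H(x, \omega_x + d_x u).
\]
The vector field $X$ is Lipschitz.
By Fenchel's inequality $\widehat L \geq 0$, and $\widehat L(x,v) = 0$ exactly when $v = X(x)$ and $H(x,\omega_x + d_xu) = \alpha(L,c)$.

A probability measure on $TM$ is \emph{closed} if it integrates $d\phi$ to zero for every $\phi \in C^1(M)$.
Examples are the time average along a closed Lipschitz curve, and any invariant measure with finite first moment of any Tonelli Lagrangian.
Integrating $\widehat L$, we see that an invariant probability measure is $c$-minimizing if and only if it is supported in the compact set $\{\widehat L = 0\}$, and that
\begin{equation}
\label{eq:alpha}
\alpha(L,c) = \max \left\{ \int (\omega - L) \, d\mu \;:\; \mu \text{ closed with compact support} \right\}.
\end{equation}
In particular, $\alpha$ is convex and lower semicontinuous in $(L,c)$.
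If $\mu$ is minimizing, then $\supp \mu$ is the graph of $X$ over $Z = \pi(\supp\mu)$, and $\pi$ conjugates the Euler--Lagrange flow on $\supp \mu$ to the flow $\varphi_t$ of $X$ on $Z$.

For a Riemannian metric, let $\|c\| = \inf_{\phi \in C^1} \max_M |\omega + d\phi|$.
This is a norm on $H^1(M;\RR)$, and its dual is the \emph{stable norm}.
For $L = \frac12 |v|^2$, Theorem \ref{thm:subsolution} and Fenchel's inequality give $\alpha(L,c) = \frac12\|c\|^2$, and the vectors in $\{\widehat L = 0\}$ have length $\|c\|$.

\subsection{Minimal sets on surfaces}
\label{sec:minimal}

Suppose that $Z$ is a minimal set of $\varphi_t$, other than a fixed point or a closed orbit.
If $Z$ has an interior point, then its boundary is a proper closed invariant subset of $Z$, so $Z = M$.
Then $\chi(M) = 0$.
Every flow without fixed points on the Klein bottle has a closed orbit \cite{Kneser}, so $M$ is a torus.

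Otherwise $Z$ is nowhere dense, and is called \emph{exceptional}.
In this case $Z$ meets every transverse arc in a nowhere dense set.
We can therefore choose a smooth chart onto $\RR^2$, with coordinates $(x,y)$, such that the arc $I = [0,1] \times \{0\}$ meets $Z$, its endpoints are not in $Z$, and $X = (X^1, X^2)$ has $X^2 > 0$ on $I$.
Identify $I$ with $[0,1]$, and let $K = Z \cap I$.

By minimality, each point of $K$ returns to $I$ in both time directions.
The returns are transverse and avoid the endpoints of $I$.
Hence the return time $r \colon K \to (0,\infty)$ is Lipschitz, and the return map $T \colon K \to K$ extends near each point to a homeomorphism between intervals that preserves membership in $K$.
The map $T$ is minimal and has no periodic point, so $K$ is a Cantor set.
The measure $\pi_*\mu$ is the normalized suspension of a $T$-invariant probability measure $\nu$.
Thus $(K,T,\n u)$ has the following form.

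\begin{definition}[Cantor system]
A \emph{Cantor system} consists of a Cantor set $K \subset (0,1)$, a minimal homeomorphism $T$ of $K$, and an invariant probability measure $\nu$, for which there is $\kappa>0$ with the following property.
Whenever $a,b \in K$ and $0 < b-a < \kappa$, each of $T$ and $T^{-1}$ maps $K \cap [a,b]$ monotonically onto the part of $K$ between the images of $a$ and $b$.
\end{definition}

The map is allowed to reverse order in some places.
The measure $\nu$ has no atoms.
A \emph{gap} is a bounded component of $\RR \setminus K$, and $|g|$ denotes the length of a gap $g$.

\subsection*{List of notation}
\begin{itemize}
\item[] $\Lip(K)$: the real Lipschitz functions on $K$.
\item[] $f_V$: the function on $K$ obtained by integrating a perturbation $V$, less its mean, up to the first return.
\item[] $|\mathbf x|$, $E(\mathbf x)$, $f(\mathbf x)$: the length of a path, its energy, and the sum of $f$ along it.
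\item[] $N(\delta)$: the number of intervals $[j\delta, (j+1)\delta)$, $j \in \mathbb Z$, that meet $K$.
\item[] $\rho(n)$: the total length of the spike gaps of age at least $n$.
\end{itemize}

\section{Second differences and pseudo-orbits}
\label{sec:response}

We treat potentials and conformal factors together, by considering Lagrangians $L + tVG$ with $V \in C^\infty(M)$ and $t$ small.
Here either $G = 1$, or else
\[
G = \tfrac12 |v|_g^2, \qquad L = WG \text{ for a positive } W \in C^2(M), \qquad c \neq 0.
\]
In both cases, $G_X(x) = G(x,X(x))$ is a Lipschitz function on $M$ that is positive on $\pi\{\widehat L = 0\}$.

\begin{definition}[Bounded response]
The pair $(L,c)$ has \emph{bounded response} to $V$ if, as $t \to 0$,
\[
\alpha(L + tVG, c) + \alpha(L - tVG, c) - 2\alpha(L,c) = O(t^2).
\]
\end{definition}

\begin{definition}[Paths and tame functions]
A \emph{path} in a Cantor system is any sequence $\mathbf x = (x_0, \dots, x_m)$ in $K$ with $m \geq 1$.
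Its \emph{jumps} are the numbers $|Tx_i - x_{i+1}|$, and it is \emph{closed} if $x_m = x_0$.
Its length, its \emph{energy}, and the sum of a function $f$ along it are
\[
|\mathbf x| = m, \qquad E(\mathbf x) = \sum_{i=0}^{m-1} |Tx_i - x_{i+1}|^2, \qquad f(\mathbf x) = \sum_{i=0}^{m-1} f(x_i).
\]
A function $f \in \Lip(K)$ is \emph{tame} if there is a constant $C_f$ such that every closed path satisfies
\[
|f(\mathbf x)| \leq C_f \sqrt{|\mathbf x| \, E(\mathbf x)}.
\]
\end{definition}

Tame functions form a vector space.
We say that a sequence in $\Lip(K)$ converges \emph{weakly} if it converges uniformly and has bounded Lipschitz constants.
A linear functional is \emph{weakly continuous} if it respects such limits.
Consider the following two ways in which tame functions might be abundant.
\begin{enumerate}[(A)]
\item Every weakly continuous linear functional on $\Lip(K)$ that vanishes on all tame functions is a multiple of $\nu$.
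\item For every locally constant $s \colon K \to \{\pm 1\}$, there is a tame $f$ such that $s(x)(f(x') - f(x)) \geq x' - x$ for all sufficiently close $x < x'$ in $K$.
\end{enumerate}

\begin{theorem}
\label{thm:response}
Suppose that $(L,c)$ has bounded response to every $V_j$.
Then there is a unique $c$-minimizing measure $\mu$, and $Z = \pi(\supp \mu)$ is minimal.
If $Z$ is exceptional, then the Cantor system of Section \ref{sec:minimal} satisfies \textup{(A)} and \textup{(B)}.
\end{theorem}

We begin with the first assertion.

\begin{lemma}
\label{lem:unique}
Under this hypothesis, $\mu$ is unique and $Z$ is minimal.
Moreover, if $V$ is one of the $V_j$ and $m_V = \int VG \, d\mu$, then
\begin{equation}
\label{eq:taylor}
\alpha(L + tVG, c) = \alpha(L,c) - t\, m_V + O(t^2).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu$ be any minimizing measure.
By \eqref{eq:alpha}, we have $\alpha(L \pm tVG, c) \geq \alpha(L,c) \mp t\,m_V$.
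The sum of the two excesses is $O(t^2)$, which proves \eqref{eq:taylor}.
It follows that $m_{V_j}$ does not depend on $\mu$, and so neither does the measure $G_X \cdot \pi_*\mu$.
Since $G_X$ is positive on $\pi\{\widehat L = 0\}$ and $\mu$ is carried by the graph of $X$, this determines $\mu$.

Any non-empty closed invariant subset of $\supp\mu$ carries an invariant probability measure.
That measure is supported in $\{\widehat L = 0\}$, so it equals $\mu$.
Thus $Z$ is minimal.
\end{proof}

For the rest of this section, assume that $Z$ is exceptional.
For $V \in C^1(M)$ and $x \in K$, define
\[
F_V(x) = \int_0^{r(x)} (VG_X)(\varphi_t x) \, dt, \qquad f_V = F_V - m_V r.
\]
Since $\pi_*\mu$ is the suspension of $\nu$, we have $f_V = PF_V$, where
\[
PF = F - \frac{\int F \, d\nu}{\int r \, d\nu} \, r.
\]
The map $V \mapsto f_V$ is linear and bounded from $C^1(M)$ to $\Lip(K)$.

\begin{lemma}
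\label{lem:tame}
If $V$ is in the span of the $V_j$, then $f_V$ is tame.
\end{lemma}

\begin{proof}
We may take $V = V_j$.
We first estimate the cost of one jump.
Choose $t_1 \in (0, \min r)$ so small that $\varphi_t(I)$ lies in the chart for $-t_1 \leq t \leq 0$.
For $a \in K$ and $b \in I$, define in this chart
\[
\gamma_{a,b}(t) = \varphi_t(a) + (1 + t/t_1)(b-a), \qquad -t_1 \leq t \leq 0.
\]
The action of $L - \omega$ along $\gamma_{a,b}$ is a $C^2$ function of $b$, with second derivative bounded uniformly in $a$.
As $\gamma_{a,a}$ is an extremal, the first derivative at $b = a$ is given by $\partial_v (L-\omega)(a,X(a)) = d_a u$.
Therefore the action of $\widehat L$ along $\gamma_{a,b}$ has a uniformly Lipschitz derivative in $b$, and vanishes together with this derivative at $b=a$.
It is thus $O(|b-a|^2)$.
The integrals of $VG$ along $\gamma_{a,b}$ and $\gamma_{a,a}$ differ by $O(|b-a|)$.

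Let $\mathbf x$ be a closed path of length $m$ and energy $E$.
Note that $0 < E \leq m$.
For each $i$, follow the orbit of $x_i$ for time $r(x_i)$, replacing its final portion by $\gamma_{Tx_i, x_{i+1}}$.
This gives a closed curve $\gamma$ of period $S = \sum_{i<m} r(x_i) = O(m)$.
The sum of the jumps is at most $\sqrt{mE}$, so
\[
\int_\gamma \widehat L = O(E), \qquad D := \int_\gamma VG - S\, m_V = f_V(\mathbf x) + O(\sqrt{mE}).
\]
Apply \eqref{eq:alpha} to $L + tVG$ and the time average along $\gamma$, and use \eqref{eq:taylor}.
We obtain constants $t_0, C > 0$, independent of $\mathbf x$, such that
\[
\int_\gamma \widehat L + tD + CSt^2 \geq 0 \qquad \text{for } |t| \leq t_0.
\]
Taking $t = \pm t_0 \sqrt{E/m}$ gives $D = O(\sqrt{mE})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:response}]
It remains to verify (A) and (B), which we do with perturbations concentrated next to $I$.
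For small $y \geq 0$, the orbit of $(x,0) \in I$ is a graph $y \mapsto (h_y(x), y)$.
Here $h_0$ is the identity, and by Gronwall's inequality the difference quotients of $h_y$ lie in $[\frac12, 2]$.
Let $V(x,y) = F(x)\chi(y)$, where $F \in C_c^\infty(0,1)$, and $\chi \geq 0$ is a smooth function of integral one supported in $(0,\eta)$.
For small $\eta$, an orbit segment between consecutive returns meets $\supp V$ only just after leaving $I$.
Hence
\begin{equation}
\label{eq:test}
F_V(x) = \int F(h_y(x)) \, w_y(x) \, \chi(y) \, dy, \qquad w_y(x) = \frac{G_X}{X^2}(h_y(x), y).
\end{equation}
On $K$, the functions $w_y$ are uniformly Lipschitz and lie between two positive constants.

Let $\Lambda$ be weakly continuous and vanish on tame functions.
By Lemma \ref{lem:tame} and density in $C^1(M)$, we have $\Lambda(PF_V) = 0$ for every $V \in C^1(M)$.
As $\eta \to 0$, the function \eqref{eq:test} converges weakly to $Fw_0$, so $\Lambda(P(Fw_0)) = 0$.
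By extension and mollification, every element of $\Lip(K)$ is a weak limit of functions of the form $Fw_0$.
Thus $\Lambda \circ P = 0$, and $\Lambda$ is a multiple of $\nu$.
This proves (A).

For (B), fix $s$ and a large number $A$.
Cover $K$ by the interiors of finitely many disjoint closed intervals in $(0,1)$, each of length less than $1/A$, on each of which $s$ is constant.
Choose $F$ with $|F| \leq 1$ and with $F' = As$ on these intervals, and then take $\eta$ small.
By \eqref{eq:test}, $F_V$ and $m_V$ are bounded independently of $A$, and for all sufficiently close $x < x'$ in $K$,
\[
s(x)\big(f_V(x') - f_V(x)\big) \geq (c_1 A - c_2)(x' - x),
\]
where $c_1, c_2 > 0$ do not depend on $A$.
Choose $A$ with $c_1A - c_2 \geq 2$.
If $V'$ is in the span of the $V_j$ and is close enough to $V$ in $C^1(M)$, then $f_{V'}$ is the required tame function.
\end{proof}

\section{An obstruction for Cantor systems}
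\label{sec:cantor}

This section contains the main step of the argument.

\begin{theorem}
\label{thm:cantor}
No Cantor system satisfies both \textup{(A)} and \textup{(B)}.
\end{theorem}

\noindent\textit{Outline of proof.}
\begin{enumerate}[(i)]
\item Any two points can be joined by a path for which the product of length and energy is small (Lemma \ref{lem:paths}).
\item We use these paths to close up the orbits that bound a complementary region of the suspension. The alternating sum of a tame function along these orbits is then small compared with the area that has been cut off (Lemmas \ref{lem:polygon} and \ref{lem:truncation}).
\item Property (A) now forces $K$ to be a null set with an invariant orientation, and (B) forces the gaps to shrink faster than any power (Lemmas \ref{lem:structure} and \ref{lem:decay}).
\item With such rapid decay, some tame function measures the displacement of $T$ in terms of $\nu$ (Lemma \ref{lem:coboundary}). Close returns are far closer in length than in $\nu$-measure, and this contradicts tameness.
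\end{enumerate}

\begin{lemma}
\label{lem:paths}
Fix an integer $p \geq 1$.
For all sufficiently small $\delta>0$ and all $x,y \in K$, there is a path from $x$ to $y$, whose last jump is zero, with length at most $2N(\delta) + 2p$ and energy at most $N(\delta)\delta^2/p$.
\end{lemma}

\begin{proof}
Take a non-empty clopen set so small that its return times are at least $p$.
By minimality they are bounded and locally constant, so they decompose $K$ into finitely many clopen towers.
In a tower of height $h$, mark the floors $0, p, \dots, (\lfloor h/p \rfloor - 1)p$.
The union $B$ of the marked floors is clopen, and its return times lie in $[p, 2p)$.

The compact sets $B, TB, \dots, T^{p-1}B$ are disjoint.
Let $\delta$ be smaller than their mutual distances, and call the intervals $[j\delta, (j+1)\delta)$ cells.
One of these sets, say $B'$, meets at most $N(\delta)/p$ cells.
Form a directed graph on the cells meeting $B'$, with an edge from $J$ to $J'$ if some point of $B' \cap J$ makes its first return to $B'$ in $J'$.
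By minimality, this graph is strongly connected.

Choose $x' = T^i x$ and $y' = T^{-j}y$ in $B'$, with $1 \leq i,j \leq 2p$.
Join the cell of $x'$ to the cell of $y'$ by a directed walk with no repeated vertex.
Follow the orbit from $x$ to $x'$, then an orbit segment realizing each edge of the walk, and then the orbit from $y'$ to $y$.
Each segment has length at most $2p$, and there is one jump, of size less than $\delta$, for each vertex of the walk.
\end{proof}

Call a point of $K$ an \emph{endpoint} if $K$ accumulates on it from only one side.
The set of endpoints is invariant under $T$ and $T^{-1}$.
Each endpoint other than $\min K$ and $\max K$ bounds exactly one gap.
The next lemma is the discrete form of the description of a complementary region of a lamination as an ideal polygon.

\begin{lemma}
\label{lem:polygon}
There is a non-empty finite set $\mathcal P$ of orbits of endpoints, with involutions $O \mapsto O^+$ and $O \mapsto O^-$ and a function $\eps \colon \mathcal P \to \{\pm 1\}$, such that the following hold.
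\begin{enumerate}[(i)]
\item $\eps(O^+) = \eps(O^-) = -\eps(O)$.
\item For each $O \in \mathcal P$ there are $a \in O$ and $b \in O^+$ such that $T^ka$ and $T^kb$ bound a gap for all $k \geq 0$. The same is true with $O^-$ and $T^{-k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call an endpoint \emph{ordinary} if it bounds a gap of length less than $\kappa$, and write $a^*$ for the other end of that gap.
All but finitely many endpoints are ordinary.
If $a$ and $Ta$ are ordinary, then $(Ta)^* = T(a^*)$, by the definition of $\kappa$.

Let $O$ be the orbit of an endpoint $a$.
For all large $k$, the points $(T^ka)^*$ therefore lie on a single orbit $O^+$.
Define $O^-$ in the same way with $T^{-k}$.
Both operations are involutions.
The lengths of the gaps at $T^k a$ tend to zero as $|k| \to \infty$.
If we had $O^+ = O$, then $|T^{k+m}a - T^ka| \to 0$ as $k \to \infty$ for some $m \neq 0$, and $T$ would have a periodic point.
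So $O^+ \neq O$, and likewise $O^- \neq O$.

Join each orbit $O$ of endpoints to $O^+$ and to $O^-$, and let $\mathcal P$ be a component of the resulting graph.
If all points of some $O \in \mathcal P$ are ordinary, then $O^+ = O^-$, and $\mathcal P$ has two elements.
Otherwise $\mathcal P$ is finite, since only finitely many orbits contain an endpoint that is not ordinary.
Hence $\mathcal P$ is a cycle in which the two kinds of edges alternate.
Its length is even, and we assign alternating signs.
\end{proof}

We fix $\mathcal P$, and write $\eps(x) = \eps(O)$ for $x \in O$.
The pairs $\{O,O^+\}$ are the \emph{forward spikes}, and the pairs $\{O,O^-\}$ are the \emph{backward spikes}; a forward and a backward spike are always regarded as distinct.
Each spike $S$ comes with a sequence of gaps $g_{S,0}, g_{S,1}, \dots$, each obtained from the one before by applying $T$ (if $S$ is forward) or $T^{-1}$ (if $S$ is backward) to its ends.
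After discarding initial terms and renumbering, all the gaps $g_{S,k}$ are distinct.
We call $g_{S,k}$ a \emph{spike gap} of \emph{age} $k$, and set
\[
\rho(n) = \sum_S \sum_{k \geq n} |g_{S,k}|.
\]
Then $0 < \rho(n) \leq 1$ and $\rho(n) \to 0$.
Let $Q$ be the finite set of points on orbits in $\mathcal P$ that do not bound a spike gap.

For a spike gap $g = (a,b)$ and a function $f$ on $K$, put
\[
\eps(g) = \eps(b), \qquad \partial f(g) = \eps(a)f(a) + \eps(b) f(b) = \eps(g)\big(f(b) - f(a)\big).
\]
The alternating sum of $f \in \Lip(K)$ along the orbits in $\mathcal P$ is
\[
\Lambda(f) = \sum_{x \in Q} \eps(x) f(x) + \sum_S \sum_{k \geq 0} \partial f(g_{S,k}).
\]
Since the gap lengths are summable, $\Lambda$ is weakly continuous by dominated convergence.

\begin{lemma}
\label{lem:truncation}
Let $R_n \in [\rho(n), 1]$, and suppose that for each $n$ the set $K$ can be covered by $O(n)$ intervals of total length at most $R_n$.
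Then there are sets $\Omega_n$ of spike gaps, containing all those of age at least $2n$ and none of age less than $n$, such that every tame $f$ satisfies
\[
\Lambda(f) - \sum_{g \in \Omega_n} \partial f(g) = o(R_n).
\]
\end{lemma}

\begin{proof}
Put $\delta = R_n/n$.
The covering hypothesis gives $N(\delta) = O(n)$.
For each spike $S$, choose $k_S \in [n,2n)$ with $|g_{S,k_S}| \leq \delta$, and let $a_S$ be the left end of this gap.
For $O \in \mathcal P$, let $\mathbf x_O$ be the segment of $O$ that starts at the chosen gap of its backward spike and ends at the chosen gap of its forward spike.
It has length $O(n)$ and energy zero.
Let $\Omega_n$ consist of the gaps $g_{S,k}$ with $k \geq k_S$ for forward $S$, and with $k > k_S$ for backward $S$.
Then
\begin{equation}
\label{eq:alternating}
\sum_{O \in \mathcal P} \eps(O) f(\mathbf x_O) = \Lambda(f) - \sum_{g \in \Omega_n} \partial f(g).
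\end{equation}

Fix $z \in K$ and an integer $p$, and let $n \geq p$ be large.
Using Lemma \ref{lem:paths}, choose a path from $a_S$ to $z$ for each forward spike $S$, and a path from $z$ to $a_S$ for each backward spike $S$.
For each $O$, concatenate the path of its backward spike, the segment $\mathbf x_O$, and the path of its forward spike, moving the final points of the first two pieces by at most $\delta$ so that they fit.
Moving a final point does not change the sum of $f$ along a path.
We obtain a closed path $\mathbf y_O$ with
\[
|\mathbf y_O| = O(n), \qquad E(\mathbf y_O) \leq \big(2N(\delta)/p + 2\big)\delta^2,
\]
where the implied constant is independent of $p$.

Each connecting path is used by two orbits, and these have opposite signs.
So \eqref{eq:alternating} equals $\sum_O \eps(O) f(\mathbf y_O)$.
By tameness, its absolute value is at most
\[
C \sqrt{n\,(n/p + 1)} \; \delta = C R_n \sqrt{1/p + 1/n},
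\]
with $C$ independent of $n$ and $p$.
Since $p$ is arbitrary, the lemma follows.
\end{proof}

From here on, we assume (A) and (B), and work towards a contradiction.

\begin{lemma}
\label{lem:structure}
The functional $\Lambda$ is zero, $\Leb(K) = 0$, and all but finitely many gaps are spike gaps.
There is a locally constant $s \colon K \to \{\pm 1\}$ that equals $\eps(g)$ at both ends of each spike gap $g$.
Moreover, $s(Tx) = s(x)$ if $T$ is increasing near $x$, and $s(Tx) = -s(x)$ otherwise.
\end{lemma}

\begin{proof}
Lemma \ref{lem:truncation} with $R_n = 1$ shows that $\Lambda$ vanishes on tame functions.
By (A), $\Lambda = \lambda\nu$ for some $\lambda \in \RR$.
Put
\[
\sigma(y) = \sum_{x \in Q, \; x > y} \eps(x),
\]
which is constant on each gap, and set $\eps(h) = 0$ for gaps $h$ that are not spike gaps.
For any gap $h$, the indicator function of the part $K_h$ of $K$ to the right of $h$ is Lipschitz on $K$.
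Evaluating $\Lambda$ on it gives
\[
\sigma(h) + \eps(h) = \lambda \, \nu(K_h).
\]
The left side is an integer, while the numbers $\nu(K_h)$ are dense in $[0,1]$ because $\nu$ has no atoms.
So $\lambda = 0$, and $\eps(h) = -\sigma(h)$ for every gap $h$.

Cut $K$ at each gap that has an end in $Q$; none of these is a spike gap.
This divides $K$ into finitely many clopen blocks, and $\sigma$ is constant on the interior of the convex hull of each.
Define $s$ on a block to be minus this constant.
By minimality, each block contains the ends of a spike gap, so $s = \pm 1$.
Hence every gap $h$ inside a block has $\eps(h) = s \neq 0$, and is a spike gap.

The Lipschitz function $f(x) = \int_{K \cap [0,x]} s(y) \, dy$ takes equal values at the two ends of each gap.
Therefore
\[
0 = \Lambda(f) = \sum_{x \in Q} \eps(x) f(x) = \int_K s(y)\sigma(y) \, dy = -\Leb(K).
\]

Finally, every $x \in K$ is a limit of spike gaps $g$ whose images $Tg$ are also spike gaps.
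Since $\eps$ is constant on orbits, $\eps(Tg) = \eps(g)$ exactly when $T$ preserves the order of the ends of $g$.
This gives the last assertion.
\end{proof}

Let $\mathcal Q_n$ be the partition of $K$ obtained by cutting at every gap other than the spike gaps of age at least $n$.
By Lemma \ref{lem:structure}, it has $O(n)$ elements, and the sum of their diameters is $\rho(n)$.

\begin{lemma}
\label{lem:decay}
For every $A>0$, we have $\rho(n) = O(n^{-A})$.
\end{lemma}

\begin{proof}
Apply (B) to the function $s$ of Lemma \ref{lem:structure}.
We get a tame $f$ with $\partial f(g) \geq |g|$ for all spike gaps of sufficiently large age.
The partitions $\mathcal Q_n$ allow us to apply Lemma \ref{lem:truncation} with $R_n = \rho(n)$.
Since $\Lambda = 0$, for large $n$ we have
\[
\rho(2n) \leq \sum_{g \in \Omega_n} \partial f(g) = o(\rho(n)).
\]
Iterating along powers of two, and using that $\rho$ is decreasing, gives the result.
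\end{proof}

Now define
\[
\theta(x) = \int_{K \cap [0,x]} s \, d\nu, \qquad \tau = \theta \circ T - \theta.
\]
The invariance of $\nu$ and the last assertion of Lemma \ref{lem:structure} give $\theta(Ty) - \theta(Tx) = \theta(y) - \theta(x)$ for nearby $x$ and $y$.
Thus $\tau$ is locally constant, and hence Lipschitz on $K$.
Clearly $\int \tau \, d\nu = 0$.

\begin{lemma}
\label{lem:coboundary}
There is a function $\psi \colon K \to \RR$ such that $(\theta + \psi) \circ T - (\theta + \psi)$ is tame, and such that, for every $A>0$, the oscillation of $\psi$ on the elements of $\mathcal Q_n$ is $O(n^{-A})$.
\end{lemma}

\begin{proof}
For $f \in \Lip(K)$, set
\[
b_f(g_{S,k}) =
\begin{cases}
-\sum_{j \geq k} \partial f(g_{S,j}) & \text{if $S$ is forward,} \\[2pt]
\phantom{-}\sum_{j > k} \partial f(g_{S,j}) & \text{if $S$ is backward,}
\end{cases}
\qquad
\psi_f(x) = \sum_{g \subset [0,x]} \eps(g) \, b_f(g),
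\]
where the last sum is over spike gaps.
If $f$ has Lipschitz constant $\ell$, then $\sum_S |b_f(g_{S,k})| \leq \ell\rho(k)$.
By Lemma \ref{lem:decay}, the series for $\psi_f$ converges absolutely, and $f \mapsto \psi_f(x)$ is weakly continuous for each $x$.
The oscillation of $\psi_f$ on an element of $\mathcal Q_n$ is at most $\ell \sum_{k \geq n} \rho(k)$, which is $O(n^{-A})$ for every $A$.

Put $\Phi f = f - \psi_f \circ T + \psi_f$.
If $g$ is a spike gap of positive age, then
\[
\partial(\Phi f)(g) = \partial f(g) - b_f(Tg) + b_f(g) = 0.
\]
Let $x<y$ be points of $K$ with $y - x < \kappa$.
For each of $f$, $\psi_f$ and $\psi_f \circ T$, the increment from $x$ to $y$ is the sum of the increments across the gaps between them.
For $f$ this holds because $\Leb(K) = 0$, and for $\psi_f$ it holds by definition.
For $\psi_f \circ T$ it holds because $T$ maps these gaps bijectively to those between $Tx$ and $Ty$.

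It follows that $\Phi f$ is constant on the elements of $\mathcal Q_{n_0}$, where $n_0 \geq 1$ is fixed with $\rho(n_0) < \kappa$.
So $\Phi$ is a weakly continuous linear map into a finite dimensional space.
If a linear form on that space vanishes on the images of all tame functions, then by (A) its composition with $\Phi$ is a multiple of $\nu$, and so it vanishes on $\Phi\tau$.
Hence $\Phi \tau = \Phi f$ for some tame $f$.
With $\psi = \psi_{f - \tau}$, this says that $f = \tau + \psi \circ T - \psi$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cantor}]
Let $\psi$ be as in Lemma \ref{lem:coboundary}.
For $x \in K$ and $y = T^qx$ with $q \geq 1$, tameness applied to the closed path $(x, Tx, \dots, T^{q-1}x, x)$ gives
\begin{equation}
\label{eq:final}
|\theta(y) - \theta(x)| \leq |\psi(y) - \psi(x)| + C\sqrt q \, |y - x|.
\end{equation}
We now choose $x$ and $q$ that violate this.

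Say that $x$ is \emph{$n$-bad} if either of the following happens.
\begin{enumerate}[(a)]
\item The interval between $x$ and one of the cuts of $\mathcal Q_n$ has $\nu$-measure less than $n^{-3}$.
\item The orbit of $x$ does not return to the element of $\mathcal Q_n$ containing $x$ within $n^3$ steps.
\end{enumerate}
Each cut contributes a set of measure at most $2n^{-3}$ to (a).
Each element of $\mathcal Q_n$ contributes a set of measure at most $n^{-3}$ to (b), because the first $n^3$ images of that set are disjoint.
So the $n$-bad points have measure $O(n^{-2})$.
By the Borel--Cantelli lemma, some $x$ is $n$-bad for only finitely many $n$.

For large $m$, choose $1 \leq q \leq m^3$ such that $y = T^qx$ lies in the same element of $\mathcal Q_m$ as $x$.
Since $y \neq x$, there is a largest $n \geq m$ for which $x$ and $y$ share an element of $\mathcal Q_n$.
Then $|y-x| \leq \rho(n)$ and $q \leq n^3$.
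By Lemmas \ref{lem:decay} and \ref{lem:coboundary}, the right side of \eqref{eq:final} is $O(n^{-4})$.

On the other hand, a cut of $\mathcal Q_{n+1}$ lies between $x$ and $y$, and $s$ is constant between them when $m$ is large.
The left side of \eqref{eq:final} is therefore at least $(n+1)^{-3}$.
Letting $m \to \infty$ gives a contradiction.
\end{proof}

\section{Almost sure periodicity}
\label{sec:proofs}

It remains to see that the hypothesis of Theorem \ref{thm:response} holds with probability one.

\begin{lemma}
\label{lem:convex}
Let $U$ be a random function.
Let $L_U = L + U$ and $G = 1$, or let $L_U = (1+U)G$ and $G = \frac12|v|_g^2$.
In the second case, restrict to $\min U > -1$ and $c \neq 0$.
For each $c$, the pair $(L_U,c)$ almost surely has bounded response to every $V_j$.
For almost every $U$, this holds for Lebesgue almost every $c$.
\end{lemma}

\begin{proof}
By \eqref{eq:alpha}, $\alpha(L_U, c)$ is a convex Borel function of $(U,c) \in C^2(M) \times H^1(M;\RR)$ on its domain.
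It is continuous along lines, so bounded response can be tested on rational $t$, and is a Borel condition.

Fix $c$, $j$, and all the $\xi_i$ with $i \neq j$.
Then $\alpha(L_U,c)$ is a finite convex function of $\xi_j$ on an open interval.
Its one-sided derivatives are monotone, hence differentiable almost everywhere, so its symmetric second differences are $O(t^2)$ at almost every point.
Since $\xi_j$ has a density and is independent of the other coefficients, the response to $V_j$ is almost surely bounded.
Intersecting over $j$ proves the first claim, and Fubini's theorem gives the second.
\end{proof}

\begin{theorem}
\label{thm:main}
Let $L$ be a Tonelli Lagrangian on $M$, let $c \in H^1(M;\RR)$, and let $U$ be a random function.
Almost surely, $L+U$ has exactly one $c$-minimizing measure, and its support is an equilibrium, a periodic orbit, or a Lipschitz graph over all of $M$.
The last case occurs only if $M$ is a torus.
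Moreover, for almost every $U$, this conclusion holds for Lebesgue almost every $c$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:convex}, it is enough to consider pairs $(L+U,c)$ with bounded response to every $V_j$.
By Theorem \ref{thm:response}, the minimizing measure is unique, and its support is a Lipschitz graph over a minimal set $Z$.
If $Z$ were exceptional, its Cantor system would satisfy (A) and (B), contrary to Theorem \ref{thm:cantor}.
The remaining possibilities, listed in Section \ref{sec:minimal}, are those in the statement.
\end{proof}

\begin{theorem}
\label{thm:metric}
Let $g$ be a smooth metric on $M$, where $M$ is not a torus and $H^1(M;\RR) \neq 0$, and let $U$ be a random function.
Almost surely on the event $\min U > -1$, the metric $(1+U)g$ has the following properties.
\begin{enumerate}[(i)]
\item For Lebesgue almost every $c$, the $c$-minimizing measure is unique and carried by a simple closed geodesic.
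\item The normal cones at the vertices of the stable unit ball cover $H^1(M;\RR)$ up to a null set, and the ball is the closed convex hull of its vertices.
\end{enumerate}
\end{theorem}

\begin{proof}
Repeat the previous proof with $G = \frac12|v|_g^2$.
For $c \neq 0$, the speed on the support is $\|c\| > 0$, so there are no equilibria.
Thus, for almost every $U$ and then almost every $c$, the set $Z$ is a closed orbit $\gamma$ of $X$.
It is a simple closed geodesic, which proves (i).

Let $\ell(\gamma)$ be its length.
Along $\gamma$, the covector $\omega + du$ is dual to the velocity and has norm $\|c\|$, so $\langle c, [\gamma] \rangle = \|c\|\,\ell(\gamma)$.
For any class $c'$, we have $\langle c', [\gamma] \rangle \leq \|c'\| \, \ell(\gamma)$.
Hence $[\gamma]/\ell(\gamma)$ lies on the stable unit sphere, and $c$ belongs to its normal cone.

Only countably many points of the sphere are positive multiples of integral classes, and we have shown that their normal cones cover almost every $c$.
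A convex cone with empty interior is a null set, so the cones at the vertices already cover almost every $c$.
The unit ball and the closed convex hull of its vertices therefore have the same support function on a dense set, and so they are equal.
\end{proof}

\begin{remark}
The dimension of $M$ enters in two ways.
It gives the bound $N(\delta) = O(1/\delta)$, which is just enough for Lemma \ref{lem:paths} to be useful, and it gives the order on $K$, which produces the gaps.
The argument does not address manifolds of higher dimension.
\end{remark}

\end{document}
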